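\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,stmaryrd}

\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem*{coro*}{Corollary}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\Lp}{\mathscr{L}_{p}(\mathscr{V})}
\newcommand{\G}{\mathrm{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\cc}{\mathrm{c}}
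\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\vpi}{\varpi}
\newcommand{\ot}{\otimes}
\newcommand{\ts}{\times}
\newcommand{\nt}{\natural}
\newcommand{\llb}{\llbracket}
\newcommand{\rrb}{\rrbracket}

\title[The main conjecture for $\GL_2\ts{\rm GU}(1)$]{Leaving the self-dual locus:\\ on the Iwasawa main conjecture for $\GL_{2}\ts{\rm GU}(1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a CM extension of a totally real field $F$. We consider a Hida family for $\GL_{2/F}\ts{\rm Res}_{E/F}\GL_1$ that meets the self-dual locus. We prove that the characteristic ideal of its Selmer group divides its $p$-adic $L$-function, in all the variables, up to a divisor pulled back from the $\GL_2$-factor. Besides $p\geq7$, the hypotheses concern only the residual representation: the field $F$ and the root number are arbitrary, and $p$ may be split, inert or ramified.

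Together with a theorem of Wan, this gives the equality of the two divisors on a class of parallel-weight families, also at inert primes.

The only Euler system we use consists of CM points. We use it over infinitely many extensions of $F$, and separate the resulting products of $L$-functions by means of limits of tamely ramified twists.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a totally real field and $E/F$ a CM quadratic extension. In \cite{Dis}, Disegni attaches a $p$-adic $L$-function $\Lp$ to Hida families for $\GL_{2/F}\ts{\rm Res}_{E/F}\GL_1$, with no condition on the splitting of $p$. He names its Iwasawa main conjecture as the principal open problem in the ordinary case.

We prove the upper bound for Selmer groups predicted by that conjecture, for every $F$ and $E$ (Theorem \ref{A}). We then obtain the equality on the families to which Wan's lower bound \cite{Wan} applies after a quadratic base change (Theorem \ref{B}).

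The difficulty is that, for a general $F$, the known Euler systems live on the self-dual locus, and there is no analogue of the classes of Kato or of Beilinson--Flach. We show that the self-dual theory over all abelian totally real extensions of $F$ already determines the bound in the cyclotomic direction.

\subsection{Statement of the main results}
Fix a prime $p\geq7$ and an isomorphism $\overline\Q_p\cong\mathbf C$. Let $\OO$ be the ring of integers of a finite extension of $\Q_p$, with uniformiser $\vpi$. We enlarge $\OO$ whenever finitely many points, characters or irreducible components need to be rational. Points and zero loci are always taken in generic fibres. As in \cite{Dis}, `ordinary' means nearly ordinary.

\subsubsection{Hida families}
Let $\X=\X_{\G}\hat\ts\X_{\rm H}$ be a Hida family in the sense of \cite[\S1.1.4]{Dis}, with non-empty self-dual locus $\X^{\rm sd}$. After normalisation we write $\X_{\G}=\Spec\I[1/p]$ for a complete local normal domain $\I$. We impose three conditions on its residual representation $\rb$ of $G_F$.
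\begin{itemize}
\item[(img)] The image of $\rb$ contains a conjugate of $\SL_2(\mathbf F_p)$.
\item[(dist)] For each $v\mid p$, the two characters occurring in $\rb_{|G_{F_v}}$ are distinct.
\item[(adm)] For some $g\in G_F-G_E$, the ratio of the eigenvalues of $\rb(g)$ equals $\overline\chi_{\rm cyc}(g)$ and is not $\pm1$.
\end{itemize}
The last condition says that there are admissible primes in the sense of \cite{BD}. By the first two, there is a representation $\rho\colon G_F\to\GL_2(\I)$ interpolating the representations $V_\pi$, normalised by $L(V_\pi,s)=L(s+1/2,\pi)$, and its ordinary filtrations have free graded pieces.

Let $\Gamma=\Gamma^+\ts\Gamma^-$ be the Galois group of the compositum of the $\Z_p$-extensions of $E$, decomposed under the complex conjugation $\cc$. Since $\X^{\rm sd}\ne\emptyset$ and $p$ is odd, there is a character $\chi\colon G_E\to\I^\ts$, the product of a finite-order character $\chi_0\in\X_{\rm H}$ and a character of $\Gamma^+$, whose restriction to the id\`eles of $F$ is inverse to the central character. Then
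$$T:=\rho_{|G_E}\ot\chi\quad\text{satisfies}\quad T^{\cc}\cong T^*(1).$$
We have $\X=\Spec R[1/p]$ with $R:=\I\llb\Gamma\rrb$. The Galois representation over $\X$ is the twist of $T$ by the tautological character of $\Gamma$, and $\X^{\rm sd}$ corresponds to $\I\llb\Gamma^-\rrb$. For $w\mid p$ we denote the ordinary submodule and quotient by $T_w^+$ and $T_w^-$.

Let $\X_{\G}^\circ\subset\X_{\G}$ be the open set of regular points at which the monodromy operators away from $p$ have their generic rank, and let $\X^\circ\subset\X$ be its preimage. It contains all classical points. A \emph{weight-two point} is a classical $x\in\X_{\G}$ of weight $(0,(2,\dots,2))$. Such points are dense. We denote by $\pi_x$ the automorphic representation attached to $x$; the character $\chi_x$ has finite order.

\subsubsection{$p$-adic $L$-functions}
By \cite[Theorem A]{Dis}, the meromorphic function $\Lp$ on $\X$ has a well-defined restriction $\mathscr L_x$ to the fibre over any weight-two point $x$. Up to a non-zero constant, its values at finite-order characters $\nu$ of $\Gamma$ are
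\begin{equation}\label{val}
\mathscr L(x,\nu):=L^{(p)}(1/2,\pi_{x,E}\ot\chi_x\nu)\prod_{w\mid p}\gamma(T^+_{x,w}\ot\nu,\psi_{E,w})^{-1}.
\end{equation}
The superscript indicates omitted Euler factors, and $\gamma$ is the Deligne--Langlands factor for the standard additive character. The function $\Lp$ is non-zero, as it interpolates values in the range of absolute convergence on a dense set.

\subsubsection{Selmer groups}
Let $\widetilde H^2_f$ be the second cohomology of Nekov\'a\v r's Selmer complex \cite{NekS} over $\X$, for the local conditions given by $T_w^+$ at $w\mid p$ and the unramified ones elsewhere. Over $\X^\circ$ its Fitting ideal is generated by an element $D\in R$ (\S\ref{sel}). The module is torsion exactly when $D\neq0$, and then $D$ generates its characteristic ideal. The specialisation $D_x\in\OO\llb\Gamma\rrb$ at $x\in\X_{\G}^\circ$ plays the same role for $T_x$, after inverting $p$.

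\subsubsection{Main theorems}

\begin{theoA}\label{A}
Let $\X$ be a Hida family with $\X^{\rm sd}\neq\emptyset$ that satisfies {\rm(img)}, {\rm(dist)} and {\rm(adm)}.
\begin{enumerate}
\item There is a non-zero $f\in\I$ such that $f\cdot\Lp\in D\cdot R$. In particular, $\widetilde H^2_f$ is torsion.
\item For every weight-two point $x$, the element $D_x$ divides $\mathscr L_x$ in $\OO\llb\Gamma\rrb[1/p]$.
\end{enumerate}
\end{theoA}

A factor from $\I$ is to be expected in part 1, since $\Lp$ has an adjoint $L$-value in its denominator. We do not determine this factor, nor the power of $p$ in part 2.

\begin{coro*}
Let $\mathsf A/F$ be a modular elliptic curve with good ordinary reduction above $p$. Suppose that $G_F\to{\rm Aut}\,\mathsf A[p]$ is surjective and satisfies {\rm(dist)}. For any ring class character $\chi$ of $E$ and any finite-order character $\nu$ of $\Gamma$,
$$L(\mathsf A_E,\chi\nu,1)\neq0\quad\Longrightarrow\quad H^1_f(E,V_p\mathsf A\ot\chi\nu)=0.$$
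\end{coro*}

For the equality, let $\pi_0$ be an ordinary cuspidal representation of parallel weight two and trivial central character, with conductor $\fn$ prime to $p$. Let $\X$ be the family through $\pi_0\boxtimes\mathbf 1$, and $\Y\subset\X_{\G}$ the parallel-weight Hida family through $\pi_0$, which is a curve. Let $\Gamma_0=\Gamma^{\rm cyc}\ts\Gamma^-$, a quotient of $\Gamma$ which equals $\Gamma$ under Leopoldt's conjecture. Denote by $\X_{\Y}\subset\X$ the product of $\Y$ and the space of characters of $\Gamma_0$. It has dimension $[F:\Q]+2$.

\begin{theoA}\label{B}
Suppose that:
\begin{itemize}
\item $p$ is unramified in $E$, and $E/F$ ramifies at some finite place not dividing $2D_F\fn$;
\item $\fn$ is squarefree, and $\rb$ satisfies {\rm(img)} and ramifies at every prime dividing $\fn$.
\end{itemize}
Then the restrictions of $\Lp$ and $D$ to $\X_{\Y}$ are non-zero, and have the same divisor up to finitely many fibres over $\Y$. Moreover,
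$$(D_x)=(\mathscr L_x)\quad\text{in }\OO\llb\Gamma_0\rrb[1/p]$$
for every weight-two point $x\in\Y$ at which the right-hand side is non-zero.
\end{theoA}

Each prime above $p$ or $\fn$ may be inert in $E$, and the root number may be either sign. If it is $-1$, differentiating along the self-dual locus gives the same equality for the cyclotomic derivatives of $\Lp$ and $D$.

\subsubsection{Previous related work}
Lower bounds for these Selmer groups are due to Skinner--Urban \cite{SU} and Wan \cite{Wan}, when $E/F$ splits above $p$. On the self-dual locus, upper bounds were obtained from CM points by Bertolini--Darmon \cite{BD}, Longo \cite{Lon}, Nekov\'a\v r \cite{NekL} and Fouquet \cite{Fou}, among others.

Off that locus and for $F=\Q$, upper bounds come from the Euler systems of Kato \cite{Kat} and Kings--Loeffler--Zerbes \cite{KLZ}. Burungale--Castella--Skinner \cite{BCS} combine such bounds with Wan's theorem over a quartic CM field to obtain equalities at split primes, and we deduce Theorem \ref{B} from Theorem \ref{A} by the same kind of base change. B\"uy\"ukboduk--Lei \cite{BL} have results towards Theorem \ref{A} when $F=\Q$ and $p$ is inert. For real quadratic $F$, Loeffler--Zerbes \cite{LZ} bound cyclotomic Selmer groups of Hilbert modular forms. We are not aware of a bound off the self-dual locus in the literature for general $F$.

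\subsection{Idea of proof, organisation of the paper, and discussion of the method}
Let $\xi$ be a finite-order character of $G_F$ of $p$-power order. A twist by $\xi$ becomes self-dual over the field cut out by $\xi$. If the root number there is $+1$, the method of \cite{BD} shows that, on the translate of the self-dual locus by $\xi$,
\begin{equation}\label{rough}
\{D(\xi)=0\}\subset\Big\{\prod_jL(\xi^j)=0\Big\},
\end{equation}
where $L$ is the $p$-adic $L$-function. Three things stand between \eqref{rough} and Theorem \ref{A}. The translates need not meet a given component of $\{D=0\}$; the factor $j=1$ must be isolated; and the product may vanish identically.

We deal with the first two by adding variables, which parametrise limits of twists ramified at auxiliary primes. Any given component can then be extended to a hypersurface $P\subset\{D=0\}$ that contains an explicit subvariety $Z$ of codimension two, defined by an Euler factor. All the translates meet $Z$, and the Euler factors tell the $L(\xi^j)$ apart along it. We deal with the third by a fixed base change. This leaves finitely many twists, which are removed by the Euler factors and the functional equation.

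In \S\ref{s2} we construct $D$ and $L$ with tame variables. In \S\ref{s3} we prove what we need on the self-dual locus. In \S\ref{s4} we form the limits and construct $P$, and in \S\ref{s5} we prove the theorems.

Limits over auxiliary primes go back to Taylor and Wiles. They were applied to Heegner points by Sweeting \cite{Swe} and to $p$-adic $L$-functions by Kriz--Nordentoft \cite{KN}. Deformations along ring class characters ramified at auxiliary split primes are central to the $p$-converse theorem announced by OpenAI; see the account of Burungale--Tian \cite{BT}. Our choice of primes is a variant of that of Mazur--Rubin \cite{MR}. We use no results from these works.

\section{Selmer determinants and modular symbols}\label{s2}

This section adapts standard constructions to twists with tame ramification. It applies equally to $T$ over $EF_1$, for any abelian totally real extension $F_1/F$.

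Let $S$ be a finite set of finite places of $F$, prime to $p$, outside which (and $p$) the objects $\rho$, $\chi$ and $E/\Q$ are unramified. Let $Q$ be a finite set of further places that split in $E$. We use the same letters for the places above them.

\subsection{Selmer determinants}\label{sel}
Let $R'$ be a complete local $\I$-algebra, and let $\Psi\colon G_E\to R'^\ts$ be residually trivial and unramified outside $pQ$. Put $T_\Psi=T\ot_{\I}R'(\Psi)$ and
$$C^S(\Psi):={\rm Cone}\Big(\RG(G_{E,SpQ},T_\Psi)\to\bigoplus_{w\mid p}\RG(E_w,T^-_{\Psi,w})\Big)[-1].$$
This complex is perfect and commutes with base change \cite{NekS}. Its Euler characteristic is zero. By (img) and Poitou--Tate duality, its residual cohomology lies in degrees $1$ and $2$. It is therefore represented by a square matrix, whose determinant is defined up to a unit.

Suppose that $\I\to R'$ factors through an $\OO$-valued point $x\in\X_{\G}^\circ$. We define $C(\Psi)$ by adding to the local terms the complexes
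$$\RG\big(k_v,(H^1(I_v,T_x)/{\rm tors})\ot\Psi\big)[-1],\qquad v\in S.$$
It has the same properties, and $\det C^S=\det C\cdot\prod_{v\in S}e_v$. Here $e_v$ is the Euler factor of $(T_\Psi)_{I_v}(-1)$, which on $\X_{\G}^\circ$ is the specialisation of the generic one.

Now take $R'=R[G]$, where $G$ is the Galois group of a finite abelian $p$-extension of $E$ unramified outside $Q$, and $\Psi$ tautological. Up to a unit, $\prod e_v$ is a distinguished polynomial in the cyclotomic variable. It divides $\det C^S$ on a dense set of fibres, so the Weierstrass remainder vanishes. We define
$$D_Q:=\det C^S(\Psi)\Big/\prod_{v\in S}e_v\ \in R[G],\qquad D:=D_\emptyset.$$
Adding to $Q$ a place where $\Psi$ is unramified multiplies $D_Q$ by the Euler factors of $T_\Psi(-1)$ above that place. By Shapiro's lemma, the determinant over $EF_1$ is the product of those of the twists $T\ot\sigma$, for the characters $\sigma$ of $\Gal(F_1/F)$.

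Finally let $R'=\OO/\vpi^m$, over a point $x\in\X_{\G}^\circ$. Let $\Sel(\Psi)\subset H^1(E,T_\Psi)$ be the image of $H^1(C(\Psi))$, and $\Sel^*(\Psi)\subset H^1(E,T_\Psi^\vee(1))$ the dual Selmer group. The former has no condition at $Q$, and classes in the latter vanish at $Q$. At $S$, both conditions agree with the unramified one up to a power of $\vpi$ depending only on $x$. Poitou--Tate duality gives exact sequences
\begin{equation}\label{PT}
\begin{gathered}
\bigoplus_{w\mid p}H^0(E_w,T^-_{\Psi,w})\to H^1(C(\Psi))\to\Sel(\Psi)\to0,\\
0\to\Sel^*(\Psi)^\vee\to H^2(C(\Psi))\to M_S\oplus\bigoplus_{w\mid p}H^2(E_w,T^+_{\Psi,w})\oplus\bigoplus_{\lambda\in Q}H^2(E_\lambda,T_\Psi)\to0,
\end{gathered}
\end{equation}
where $M_S$ is a quotient of $\bigoplus_{v\in S}H^1(I_v,T_x)_{\rm tors}$.

\subsection{Modular symbols}
We need $p$-adic $L$-functions whose denominators do not depend on $Q$. For a tame character $\mu$ of $E_\lambda^\ts$, ramified or not, put $g_\lambda(\mu)=\sum_{u\in k_\lambda^\ts}\mu(u/\vpi_\lambda)\psi_{E,\lambda}(u/\vpi_\lambda)$. For a weight-two point $x$ and a character $\nu$ of $p$-power order unramified outside $pQ$, put
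$$\mathscr L_Q(x,\nu):=L^{(pQ)}(1/2,\pi_{x,E}\ot\chi_x\nu)\prod_{w\mid p}\gamma(T^+_{x,w}\ot\nu,\psi_{E,w})^{-1}\prod_{\lambda\in Q}g_\lambda(\chi_x\nu).$$
Let $\iota$ be the $\I$-linear involution $[g]\mapsto[g^\cc]^{-1}$ of a group algebra. Let $N_\lambda=\sum_{u\in k_\lambda^\ts}[u]$, viewed in a Galois group algebra by class field theory.

\begin{prop}\label{MS}
Let $x_0$ be a weight-two point. There are elements $L_Q\in R[G]$, and constants $\Omega_x$ independent of $Q$, such that
$$L_Q(x,\nu)=\Omega_x\,\mathscr L_Q(x,\nu)$$
for all weight-two $x$ and all finite-order characters $\nu$ of $\Gamma\ts G$. We have $\Omega_x\neq0$ for all $x$ in a Zariski neighbourhood of $x_0$. If the field cut out by $G$ is Galois over $F$, then $\iota L_Q$ is congruent to a unit multiple of $L_Q$ modulo the ideal $(N_\lambda)_{\lambda\in Q}$.
\end{prop}

\begin{proof}
We use modular symbols for $\GL_{2/E}$, as in \cite{Har,BW}. The character $\chi/\chi_0$ is absorbed by an automorphism of $\I\llb\Gamma\rrb$, so we consider the cuspidal representations $\Pi_x=\pi_{x,E}\ot\chi_0$. Their tame conductor is independent of $x$. Let $d=[F:\Q]$. Let $H$ be the inverse limit, over the levels $U^1_1(p^r)$, of the ordinary Borel--Moore homology in degree $d$, with coefficients in $\OO$ and the tame level of the newvector.

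The representation $\Pi_x$ contributes to cohomology in degrees $d,\dots,2d$, with multiplicity one in degree $d$. The ordinary homology in the tower is computed by a perfect complex over the weight algebra, which specialises to the complexes of finite level (\cite{Hid}, \cite[\S6]{KT}). Hence the base change $H_{\I}$ of $H$ along the Hecke eigensystem is a finite $\I$-module, and its fibre at $x$ is dual to the line spanned by the ordinary eigenclass of $\Pi_x$. So $H_{\I}$ has generic rank one and is free near $x_0$. Fix a map $\ell\colon H_{\I}\to\I$ that does not vanish at $x_0$.

Consider the Borel--Moore $d$-cycles
$$t\mapsto\begin{pmatrix}t&\\&1\end{pmatrix}\prod_{w\mid p}n(\vpi_w^{-r})\prod_{\lambda\in Q}n(\vpi_\lambda^{-1})\begin{pmatrix}\vpi_\lambda^{-j_\lambda}&\\&1\end{pmatrix},\qquad j_\lambda\in\{0,1,2\},$$
where $n(\cdot)$ is upper unipotent. The variable $t$ runs through a component of the quotient of $E^\ts\backslash\A_E^\ts$ by $(S^1)^d$ and by the units congruent to $1$ modulo $\prod_w\vpi_w^r\prod_\lambda\vpi_\lambda$. Weight each component by the ray class of $t\prod_w\vpi_w^{-r}\prod_\lambda\vpi_\lambda^{-1}$, project to the ordinary part, and apply $\prod_w\mathrm U_w^{-r}$. The coset decomposition of $\mathrm U_w$ shows that the results are compatible as $r$ varies. Applying $\ell$ gives elements $L_Q^{(j)}\in R[G]$.

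In the Kirillov model at $\lambda$, the characteristic function of the units is a combination of the translates of the spherical vector by ${\rm diag}(\vpi_\lambda^{-j},1)$ for $j=0,1,2$. The coefficients are those of the Euler polynomial, so they lie in $\I$. Let $L_Q$ be the corresponding combination of the $L_Q^{(j)}$.

The value $L_Q(x,\nu)$ is a Hecke integral divided by the volume of the level. It unfolds into local factors. These are the $L$-factor at finite $v\nmid pQ$, the Gauss sum $g_\lambda$ at $\lambda\in Q$, and a non-zero constant at infinity. At $w\mid p$ we get $\int_{\vpi_w^{-r}\OO_{E,w}}\psi(a)(\alpha_w\nu)(a)\,da$, where $\alpha_w$ is the character of $T^+_{x,w}(-1)$; for large $r$ this is the stated inverse $\gamma$-factor up to a constant. After a translation by the class of the different, we obtain the interpolation formula.

If $j_\lambda\geq1$, the cycles are unchanged by the units at $\lambda$, so $N_\lambda$ divides $L_Q^{(j)}$. It remains to prove a functional equation for $L_Q^{(0)}$. Use the global functional equation, together with the following local identities. At $w\mid p$ we have $\gamma(V)=\gamma(V^+)\gamma(V^-)$ and $\gamma(V^-)\gamma(V^{-*}(1))=\pm1$. At $\lambda\in Q$ we have the local functional equation, and the Weyl element sends $n(\vpi_\lambda^{-1})$ into ${\rm diag}(\vpi_\lambda,\vpi_\lambda^{-1})\,n(-\vpi_\lambda^{-1})\GL_2(\OO_{E,\lambda})$. We find $\iota L_Q^{(0)}(x)=\epsilon_x[g]L_Q^{(0)}(x)$, for a constant $\epsilon_x$ and a fixed $\cc$-invariant $g$. Since $\iota^2=1$, we may take $\epsilon_x=\pm1$. One of the signs occurs on a dense set, and the identity follows.
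\end{proof}

Put $L:=L_\emptyset$. The interpolation formula has three consequences.
\begin{itemize}
\item We have $L=\Omega\cdot\Lp$ with $\Omega\in{\rm Frac}(\I)^\ts$, since the ratio is constant on a dense set of fibres. In particular $L\neq0$.
\item Adding to $Q$ a place unramified in $G$ multiplies $L_Q$ by a unit and by the Euler factors of $T_\Psi$ above that place.
\item If $F_1/F$ is unramified at $Q$, then $\mathscr L_Q$ over $EF_1$ is the product of the values $\mathscr L_Q$ for the twists $T\ot\sigma$, up to a root of unity independent of $\nu$. This follows from the inductivity of $L$- and $\gamma$-factors and from the Hasse--Davenport relation.
\end{itemize}

\section{The self-dual locus}\label{s3}

We collect the input from CM points, over fields for which the root number is $+1$.

Fix a totally real quadratic extension $F'/F$, with character $\eta'$, subject to two conditions. We require $F'_v\cong E_v$ whenever $v\mid p$ or $v$ is a finite place where one of $\rho$, $\chi$, $E/F$ ramifies. We also require $F'$ to ramify at some other place $\mathfrak r\nmid2$. Enlarge $S$ so that $F'/F$ is unramified outside $Sp$. Fix an element $\varepsilon_0\in G_E$ of a pro-$2$ subgroup of inertia at $\mathfrak r$ with $\eta'(\varepsilon_0)=-1$. It acts trivially on $T$.

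Call a field \emph{good} if it is the compositum $F_1$ of $F'$ with a finite abelian $p$-extension of $F$. Then $[F_1:\Q]$ is even. The extension $E_1:=EF_1$ of $F_1$ is unramified at all finite places, and split above $p$ and wherever $\rho$ or $\chi$ ramifies. Let $B\supset E_1$ be the quaternion algebra over $F_1$ ramified exactly at infinity. We identify $B$ with a matrix algebra at the finite places, so that the integers of $E_1$ are integral matrices, and diagonal at the split places.

\subsection{Non-vanishing}

\begin{lemm}\label{CV}
Let $F_1$ be good and $x$ a weight-two point. Then $\mathscr L(x,\nu)\neq0$ over $E_1$ for some finite-order character $\nu$ of $\Gamma_{E_1}^-$.
\end{lemm}

\begin{proof}
This is the argument of Cornut--Vatsal, in a case without genus characters. We drop the subscripts $1$ and $x$. It suffices to find a non-zero central value with $\nu$ highly ramified at every place above $p$. Fix $P\mid p$, and twist $\chi$ so that it is highly ramified at the other places above $p$. Choose $\varphi\neq0$ in the transfer of $\pi$ to $B^\ts$, on which the units of $E$ away from $P$ act by $\chi^{-1}$. Let $\mathscr C$ be the ring class group of conductor $P^\infty$, and $\Delta$ its torsion subgroup.

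No $\delta\neq1$ in $\Delta$ is \emph{$P$-rational}, that is, represented by an id\`ele $t$ with $t_P=1$. Indeed, a power of such a $t$ is the product of some $e\in E^\ts$, an id\`ele of $F$, and a unit away from $P$. Looking at $P$ gives $e\in F$. So the ideal of $t$ is $\cc$-invariant. It comes from $F$ because $E/F$ is unramified, whence $\delta=1$.

We may therefore apply \cite[Theorem 2.9, Corollary 2.10]{CV}, which says the following. Fix a level for $B^\ts$ and a compact open subgroup $U$ of the finite id\`eles of $E$. If $\gamma\in B_P^\ts$ has large conductor, the tuples $(\delta t\gamma)_{\delta\in\Delta}$ with $t\in t_0U$ cover the product of the fibres of the reduced norm through the points $\delta t_0\gamma$.

Suppose that, for all but finitely many characters $\nu$ of $\mathscr C/\Delta$, the periods against $\chi\nu$ of all the translates $\varphi(\cdot\,\gamma)$ vanish. Then the functions $t\mapsto\sum_\delta\chi(\delta t)\varphi(\delta t\gamma)$ are invariant under an open subgroup independent of $\gamma$. Varying one entry of the tuple at a time, we see that $\varphi$ is constant on every fibre where $\eta_{E/F}\circ{\rm Nrd}=1$. As $\pi$ is cuspidal, these constants are zero. Hence $\pi\cong\pi\ot\eta_{E/F}$, contrary to (img). So there are non-zero periods of arbitrarily large conductor, and we conclude by Waldspurger's formula \cite{Wal}.
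\end{proof}

\begin{lemm}\label{nat}
There is a finite layer $F_m$ of the $\Gamma^+$-extension of $F$ with the following property. Let $F^\nt=F'F_m$ and $E^\nt=EF^\nt$. Let $L^\nt\in\I\llb\Gamma^+\ts\Gamma^-_{E^\nt}\rrb$ be the image of the function of Proposition \ref{MS} for $E^\nt$. Then $L^\nt(\xi)\neq0$ in $\I\llb\Gamma^-_{E^\nt}\rrb[\xi]$ for every finite-order character $\xi$ of $\Gamma^+$.
\end{lemm}

\begin{proof}
For any layer $F_m$, let $\mathscr B_m$ be the set of $\xi$ where the corresponding function vanishes, and let $\widehat G_m$ be the dual of $\Gal(F_m/F)$. The set $\mathscr B_m$ is stable under $\widehat G_m$, and does not contain $1$ by Lemma \ref{CV}. By Monsky's theorem on torsion zeros of power series \cite[Theorem 2.6]{Mon}, it is a finite union of torsion cosets of subtori.

Choose a larger layer $F_{m'}$ such that $\widehat G_{m'}$ meets each of these cosets. The factorisation of $L$-functions gives $\mathscr B_{m'}\subset\widehat G_{m'}\mathscr B_m$. Each coset on the right meets $\widehat G_{m'}$, whereas $\mathscr B_{m'}$ does not. So $\mathscr B_{m'}$ is empty or has smaller dimension than $\mathscr B_m$. We conclude by induction.
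\end{proof}

We fix $F^\nt$ from now on, and let $\widehat G$ be the dual of $\Gal(F^\nt/F)$.

\subsection{The reciprocity law}
The next result is the first reciprocity law of \cite{BD}. We need it for characters modulo $\vpi^m$, uniformly in the conductor.

\begin{prop}\label{ES}
Let $F_1$ be good and $x$ a weight-two point. Let $Q$ be a finite set of places of $F_1$, split in $E_1$ and prime to $Sp$ and to the different. Let $G_Q^-$ be the maximal pro-$p$ quotient of the ring class group of $E_1$ of conductor $p^\infty Q$. There is $\Theta_Q\in\OO\llb G_Q^-\rrb$ with the following properties.
\begin{enumerate}
\item Up to a unit of $\OO\llb G_Q^-\rrb$ and a non-zero constant independent of $Q$, it interpolates the values $\mathscr L_Q(x,\nu)$ over $E_1$.
\item Let $\nu\colon G_Q^-\to(\OO/\vpi^m)^\ts$ be a character. Suppose that $\vpi^b$ kills $H^1(E_{1,v},T_\nu)$ for $v\in S$, and that $T^-_{\nu,w}/\vpi^b$ is a non-trivial character for $w\mid p$. Then $\vpi^c\Theta_Q(\nu)$ kills $\Sel^*(\nu)$, where $c$ depends on $b$ but not on $Q$, $m$ or $\nu$.
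\end{enumerate}
\end{prop}

\begin{proof}
We again drop the subscripts $1$ and $x$.

\emph{The element.} Fix an $\OO$-valued form $\varphi$ in the transfer of $\pi$ to $B^\ts$, ordinary at $p$ and spherical where the data are unramified. At each remaining place $v=ww^\cc$, choose it so that its Hecke integral against $\chi_w$ and its unramified twists is the $L$-factor. Let $\varphi_Q$ be obtained by replacing the spherical vectors at $Q$ by the characteristic functions of the units. As in Proposition \ref{MS}, it is still $\OO$-valued. Put $\gamma_r=\prod_{v\mid p}n(\vpi_v^{-r})\prod_{v\in Q}n(\vpi_v^{-1})$. The sums
\begin{equation}\label{gross}
\sum_t\chi(t)\varphi_Q(t\gamma_r)[t],
\end{equation}
over the id\`ele classes of $E$ modulo the stabiliser of the level, converge after normalisation by the $\mathrm U_p$-eigenvalues and a translation. Call the limit $\theta$. Define $\theta'$ in the same way for $(\pi^\vee,\chi^{-1})$ and $[t]^{-1}$, and put $\Theta_Q=\theta\theta'$.

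At a split place, the local toric integral in Waldspurger's formula is the product of two Hecke integrals. Since $\pi_v^\vee\ot\chi_w^{-1}=\pi_v\ot\chi_{w^\cc}$, they are the integrals at $w$ and $w^\cc$ computed in Proposition \ref{MS}. This proves part 1.

\emph{The prime.} Let $\cG=\Gal(\overline F/F^{\rm sol})$, where $F^{\rm sol}$ is the maximal prosolvable extension, and let $\cG_1=\ker\rho_{|\cG}$. By (img), some $\tau_-\in\cG$ has $\rho(\tau_-)=-1$. It is central modulo $\cG_1$. So restriction to $\cG_1$ is injective on the first cohomology of $\overline T$, of its dual, and of their inductions to $F$.

Take $g$ as in (adm), multiply it by $\varepsilon_0$ if necessary, and replace it by its prime-to-$p$ part. It then fixes our good field. The eigenvalues of $\rho(g)$ are roots of unity $\epsilon$ and $\epsilon q$, where $q=\chi_{\rm cyc}(g)\not\equiv\pm1$. On $\overline W:={\rm Ind}_E^F\overline T^\vee(1)$, the eigenvalues of $g$ are $\pm1$ and $\pm q$.

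Let $0\neq z\in\Sel^*(\nu)$, and let $\overline z\in H^1(F,\overline W)$ be its last non-zero multiple by a power of $\vpi$. The span of $\overline z(\cG_1)$ contains an irreducible submodule of $\overline W$. After possibly replacing $g$ by $g\tau_-$, the eigenvalue $1$ occurs in that submodule. Thus $\overline z(gh)\notin(g-1)\overline W$ for some $h\in\cG_1$. Choose a prime $\fq$ with Frobenius close to $gh$. It is inert in $E$, the module $H^1_{\rm ur}(E_\fq,T_\nu^\vee(1))$ is free of rank one, and ${\rm loc}_\fq z$ has the same order as $z$.

\emph{The class.} Let $J$ be the Jacobian of the Shimura curve of discriminant $\fq$, of a sufficiently small level fixing $\varphi_Q$. We use the \v Cerednik--Drinfeld description of its reduction at $\fq$ (\cite[\S5]{BD}, \cite[\S1]{NekL}). The vertices of the dual graph form two copies of the class set of $B$, with adjacency given by the Hecke operator at $\fq$. The component group $\Phi$ is the cokernel of the Laplacian on divisors of degree zero. The CM point of parameter $t\gamma_r$ is defined over an abelian extension of $E$ unramified at $\fq$, and it reduces to the vertex $t\gamma_r$ in the first copy.

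Let $\mathbf T$ be the algebra of Hecke operators away from $SpQ\fq$ and of $\mathrm U$-operators at $p$. It maps to $\OO/\vpi^m$ through the eigenvalues of $\varphi_Q$. We localise at the resulting maximal ideal. This is non-Eisenstein, so conditions on degrees disappear. Since the Hecke eigenvalue at $\fq$ is congruent to $\epsilon(\mathrm N\fq+1)$, the form $\varphi_Q$ on the first copy extends to a functional $\Phi\ot_{\mathbf T}\OO/\vpi^m\to\OO/\vpi^m$.

As $\rb$ is absolutely irreducible, the module $M=T_pJ\ot_{\mathbf T}\OO/\vpi^m$ has the form $\rho\ot M_0$, with trivial Galois action on $M_0$ \cite{Car}. In particular $M$ is unramified at $\fq$. The inertia coinvariants of $T_pJ$ are an extension of the character group of the toric reduction by $\Phi(1)$. The Frobenius of $E_\fq$ acts on these two pieces by Hecke operators whose ratio is $\mathrm N\fq^2\not\equiv1$. So the extension splits, and $\Phi(1)\ot_{\mathbf T}\OO/\vpi^m$ is one of the two Frobenius eigenspaces of $M$. Each of them is isomorphic to $M_0$. Our functional therefore extends to a Galois-equivariant map $T_pJ\to\rho/\vpi^m$.

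Apply this map to the Kummer class of the CM point, twist by $\chi\nu$, and corestrict. We obtain $\kappa\in H^1(E,T_\nu)$, unramified outside $SpQ\fq$.\footnote{The opposite convention for the Hecke action exchanges $\theta$ with $\theta'$ and replaces the class by its conjugate. This does not affect $\Theta_Q$.} On inertia at $\fq$, the Kummer class of a point is its image in $\Phi$. By \eqref{gross}, the residue of $\kappa$ at $\fq$ is $\theta(\nu)$ times a generator.

\emph{The condition at $w\mid p$.} The localised Tate module $T_J$ is a lattice in a sum of ordinary representations. So it has a submodule $T_J^+$, on which $G_{E_w}$ acts through a $\mathbf T$-valued character, with torsion-free quotient $T_J^-$. The action on $T_J^-$ is abelian and potentially unramified. The image of $T_J^+$ in $T_{\nu,w}^-$ is killed by a fixed power of $\vpi$, because the two characters of $T_w$ are distinct in characteristic zero.

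A Kummer class is de Rham, so its image in the cohomology of $T_J^-[1/p]$ is potentially unramified. On $G_{E_w^{\rm ab}}$, its image in the cohomology of $T_J^-$ is thus a homomorphism to a torsion-free group that vanishes rationally. It is therefore zero. Hence a bounded multiple of the image of $\kappa$ in $H^1(E_w,T^-_{\nu,w})$ is inflated from an abelian group, and so is killed by $\vpi^b$.

We conclude by global reciprocity. The local pairings of $\kappa$ and $z$ vanish outside $Sp\fq$, and they are killed by $\vpi^c$ at $Sp$. So $\vpi^c\theta(\nu)\,{\rm loc}_\fq z=0$, and $\vpi^c\theta(\nu)z=0$.
\end{proof}

\section{Limits of tame twists}\label{s4}

We enlarge $\X$ by variables coming from auxiliary primes, and use them to connect the zeros of $D$ to the zeros of Euler factors.

We keep the notation $\cG$, $\cG_1$, $\tau_-$ from the last proof. For any point $x\in\X_{\G}$, the group $\rho_x(\cG)\subset\SL_2$ has $\SL_2(\mathbf F_p)$ as a subquotient. As $p\geq7$, it is neither finite nor solvable, and so it is Zariski dense. It follows that
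\begin{equation}\label{null}
\text{every level set of $\tr\rho_x$ on $\cG$ has Haar measure zero.}
\end{equation}

\subsection{Tame families}
Fix a non-principal ultrafilter on $\mathbf N$. We use indices $i=(k,n)$ with $n\geq k$, and iterated limits $\lim_k\lim_n$ along the ultrafilter. The words `almost all $i$' refer to this limit.

A \emph{tame family} consists of a free $\Z_p$-module $A=A^+\ts A^-$ of finite rank, on which $\cc$ acts with the indicated signs, of sets $Q_i$, and of $\cc$-equivariant homomorphisms
$$t_i\colon G_E\to A^+/p^k\ts A^-/p^n.$$
We require $t_i$ to be unramified outside $Q_i$ and trivial on the decomposition groups at $S$. The component $t_i^+$ depends only on $k$, the two components ramify at disjoint sets, and the places of $Q_i$ have norm $\equiv1\bmod p^k$. A place of $Q_i$ is \emph{inactive} if it splits completely in $E^\nt$ and its Frobenii act on $\overline T$ by $-1$. Such a place has no local cohomology, and its Euler factors are units. The other places are \emph{active}, and their number is independent of $i$.

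Put $R_A=\I\llb\Gamma\ts A\rrb$. By compactness, the elements of \S\ref{s2} have limits
$$L_A,\ D_A\in R_A.$$
We similarly have $L_A(\sigma)$ and $D_A(\sigma)$ for $T\ot\sigma$, where $\sigma\in\widehat G$. If $\sigma$ has $p$-power order, twisting by $\sigma$ is a translation in the $\Gamma^+$-variables. Over $E^\nt$ we have
$$L^\nt_A,\ D_A^\nt\in R_A^\nt:=\I\llb\Gamma^+\ts\Gamma^-_{E^\nt}\ts A\rrb.$$
Under the surjection $R_A^\nt\to R_A$, up to units,
\begin{equation}\label{artin}
D_A^\nt\mapsto\prod_{\sigma\in\widehat G}D_A(\sigma),\qquad L_A^\nt\mapsto\Omega'\prod_{\sigma\in\widehat G}L_A(\sigma),
\end{equation}
for a fixed $\Omega'\in{\rm Frac}(\I)^\ts$. The elements $N_\lambda$ tend to zero uniformly, so
\begin{equation}\label{FE}
(\iota L_A)=(L_A),\qquad(\iota L_A^\nt)=(L_A^\nt).
\end{equation}

Call a point $u$ of $R_A$ \emph{regular} if it satisfies three conditions: it lies over $\X_{\G}^\circ$; inertia at each $w\mid p$ acts non-trivially on $T^-_{u,w}$ and on $T^+_{u,w}(-1)$; and the limits of the Euler factors at the active places do not vanish at $u$. This is an open condition, stable under $\iota$.

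For each $m$ and almost all $i$, the point $u$ defines a character modulo $\vpi^m$, and so groups $\Sel_m(u)$ and $\Sel_m^*(u)$. We say that a group is \emph{bounded} if its order is bounded independently of $m$, for almost all $i$. The complexes $C$ over the fibre containing $u$ are represented by matrices of bounded size, since inactive places do not change the residual complex. These matrices have a limit, whose corank at $u$ we call the \emph{corank} $s(u)$. Thus $D_A(u)=0$ if and only if $s(u)>0$, and on the fibre $D_A$ vanishes to order at least $s(u)$.

If $u$ is regular, the local terms in \eqref{PT} are bounded. So both $\Sel_m(u)$ and $\Sel_m^*(u)$ are isomorphic to $(\OO/\vpi^m)^{s(u)}$ up to bounded groups. Conjugation identifies $\Sel^*_m(u)$ with $\Sel_m(\iota u)$ up to bounded groups. Hence
\begin{equation}\label{FED}
s(\iota u)=s(u)\quad\text{for regular }u.
\end{equation}

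\subsection{Inactive variables}
Let $\Sigma$ be a finite $\cc$-stable set of finite places of $E$. Let $K_{\Sigma,n}$ be obtained from $E(\mu_{p^n})$ by adjoining the $p^n$-th roots of all elements whose valuations outside $\Sigma$ are divisible by $p^n$. It is a finite extension of $E$, unramified outside $p\Sigma$. Suppose that $\lambda\nmid p\Sigma$ splits completely in $K_{\Sigma,n}$. By class field theory, there is a character
$$t_\lambda\colon G_E\to\Z/p^n$$
that is unramified outside $\lambda$, surjective on inertia at $\lambda$, and trivial on the decomposition groups at $\Sigma$. If $\lambda\neq\lambda^\cc$, we put $t_\lambda^\pm=t_\lambda\pm t_\lambda^\cc$.

\begin{lemm}\label{dummy}
There is a tame family $A_0$, with basis $a,a^\cc,b,b^\cc$ and no active places, such that:
\begin{enumerate}
\item the inertia groups at $Q_i$ generate the target of $t_i$;
\item the elements $D_{A_0}(\sigma)$, $L_{A_0}(\sigma)$ and $L_{A_0}^\nt$ are unit multiples of $D(\sigma)$, $L(\sigma)$ and $L^\nt$.
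\end{enumerate}
\end{lemm}

\begin{proof}
We first prove a combinatorial fact. Let $R_0$ be a finite ring of $p$-power order, and $Z_0=\Z/p^n$. If $N$ is large in terms of $R_0$ and $n$, then for every $f\in R_0[Z_0^N]$ there is a non-empty $I\subset\{1,\dots,N\}$ such that the image of $f$ under $(z_j)\mapsto\sum_{j\in I}z_j$ is the augmentation of $f$.

To see this, expand $f$ in the variables $Y_j=[1]_j-1$ and group the monomials by their support. The image in question is $\sum_{J\subset I}f_J$, where $f_J$ lies in the $|J|$-th power of the augmentation ideal of $R_0[Z_0]$. So $f_J=0$ when $|J|$ exceeds some $r$ independent of $N$. By Ramsey's theorem, we can find $I$ of any prescribed size $p^M$ such that $f_J$ depends only on $|J|$ for $J\subset I$. For large $M$, the numbers $\binom{p^M}{j}$ with $1\leq j\leq r$ vanish in $R_0$. The sum is then $f_\emptyset$, as claimed.

Now choose $N$ new primes $\lambda_j$ of degree one with Frobenius close to $\tau_-$. They are inactive and split in $K_{S,n}$. Add them and their conjugates to $Q$, and form the elements in part 2 for the character $(t^\pm_{\lambda_j})_j$. Apply the fact to all these elements at once, modulo the $n$-th power of the maximal ideal. We obtain a character $\sum_{j\in I}t^\pm_{\lambda_j}$, surjective on inertia, on which the elements do not depend to that precision. Their augmentations are unit multiples of the previous elements.

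For each $k$, do this twice with the sign $+$ and with $k$ in place of $n$. For each $(k,n)$, do it twice more with the sign $-$.
\end{proof}

\subsection{Active variables}
For $\tau\in\cG$ and $g\in A$, put
$$e_\tau(g):=1-\tr\rho(\tau)\,[g]+[g]^2\in R_A.$$

\begin{prop}\label{link}
Let $A$ be $A_0$, or a family obtained from it by applications of this proposition. Let $g\in\{a,b\}$ and $\varepsilon\in\{1,\varepsilon_0\}$. Let $u_1,u_2$ be regular points, possibly equal, of the same corank $s$ and over the same point $x$. Let $\tau_0\in\cG$ be such that $\rb(\tau_0)$ is a non-trivial unipotent and $\rho_x(\tau_0)$ has eigenvalues $\alpha_0\neq\alpha_0^{-1}$. Suppose that
$$u_h(g)=\alpha_0^{-1},\qquad u_h(g^\cc)\neq\alpha_0^{\pm1}\qquad(h=1,2).$$
Then for every $\tau\in\cG$ close enough to $\tau_0$, there is a tame family $A'=A\ts\Z_p^s$, with new anticyclotomic variables $y_1,\dots,y_s$ and the following properties.
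\begin{enumerate}
\item There are $s$ new pairs of active places $\lambda_j,\lambda_j^\cc$, and inertia at $\lambda_j$ acts through $1+y_j$. In the limit, the Frobenius at $\lambda_j$ acts on $T$ as $\tau$, maps to $g\in A$, and acts as $\varepsilon$ on the $\Z_p$-extensions of $E^\nt$. In particular, up to units,
$$L_{A'}|_{y=0}=\big(e_\tau(g)e_\tau(g^\cc)\big)^sL_A,\qquad D_{A'}|_{y=0}=\big(e_\tau(g)e_\tau(g^\cc)\big)^sD_A.$$
\item Each $(u_h,0)$ is the centre of a polydisc on which $D_{A'}$ is a non-zero constant times an integral power series congruent to $y_1'\cdots y_s'$ modulo $\vpi$. Here $y_j'$ is the rescaled coordinate $y_j$.
\item Both polydiscs meet the same irreducible component $Z$ of $\{y=0,\ e_\tau(g)=0\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Below, $c$ denotes constants that depend only on $A$, the $u_h$ and $\tau_0$. We fix $N>c$, then $m>(s+2)N+c$, and take $\tau$ with $\rho_x(\tau)\equiv\rho_x(\tau_0)$ modulo $\vpi^m$.

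\emph{Choice of the primes.} By Lemma \ref{dummy}, there is a product $\sigma_i$ of inertia elements at inactive places with $t_i(\sigma_i)=g$. We choose $\lambda_1,\dots,\lambda_s$ in turn, of degree one and with Frobenius close to
$$\sigma_i\,\varepsilon\,\tau\,\gamma_j,\qquad\gamma_j\in\cG_1,$$
the precision increasing with $n$. Let $\Sigma$ consist of $S$ and the active places chosen so far. Our element is trivial on $K_{\Sigma,n}$. So we may take $t^-_{\lambda_j}$ as the $j$-th new character, and it is trivial at the earlier active places. Our element is also trivial under the earlier active characters. This gives part 1, for any choice of the $\gamma_j$.

Modulo $\vpi^N$, the unramified cohomology at $\lambda_j$ of $T_{u_h}$ and of its dual is free of rank one. Consider the four groups $\Sel_N(u_h)$ and $\Sel_N^*(u_h)$. In each, pick a class of maximal order among those vanishing at $\lambda_1,\dots,\lambda_{j-1}$. Its last non-zero multiple is a residual class, whose restriction to $\cG_1$ has image spanning the residual representation. So this multiple vanishes at $\lambda_j$ only if $\gamma_j$ lies in one coset of a subgroup of index at least $p$. Four such cosets do not cover $\cG_1$. We choose $\gamma_j$ outside them, so that localisation at $\lambda_j$ preserves the orders of the four classes.

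Each step removes a largest cyclic summand from each kernel. After $s$ steps, the localisation maps
\begin{equation}\label{loc}
\Sel_N(u_h)\to(\OO/\vpi^N)^s,\qquad\Sel_N^*(u_h)\to(\OO/\vpi^N)^s
\end{equation}
have kernel and cokernel killed by $\vpi^c$.

\emph{An estimate.} Let $u=u_h$, and let $u'$ be the point $(u,y_1=\dots=y_s=\vpi^N)$. We claim that
\begin{equation}\label{est}
v_\vpi(D_{A'}(u'))\leq sN+c.
\end{equation}
Let $W$ be the Cartier dual of $T_{u'}/\vpi^m$, so that $W_N:=W[\vpi^N]$ is dual to $T_u/\vpi^N$. A class in $\Sel^*_m(u')[\vpi^N]$ comes from a unique $z\in H^1(E,W_N)$. By regularity, $\vpi^cz$ satisfies the conditions defining $\Sel^*_N(u)$ at all the old places. It also vanishes at the $\lambda_j^\cc$, because $e_{\tau_0}(g^\cc)$ is non-zero at $u$. Pairing with $\Sel_N(u)$ and using \eqref{loc}, we find that $\vpi^cz$ is unramified at each $\lambda_j$, after increasing $c$.

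Now $\vpi^cz$ becomes trivial in $H^1(E_{\lambda_j},W)$. Being unramified, it is the coboundary of an element of $W$ fixed by inertia. Inertia acts through $1+\vpi^N$, so this element lies in $W_N$. Thus $\vpi^cz$ vanishes at every $\lambda_j$, and lies in the kernel of the second map in \eqref{loc}.

We have shown that $\vpi^c$ kills $\Sel_m^*(u')[\vpi^N]$. As $N>c$, it kills $\Sel^*_m(u')$, which has a bounded number of generators. In \eqref{PT}, each $\lambda_j$ contributes length $N$ and the other local terms are bounded. So $H^2$ has length at most $sN+c<m$, which proves \eqref{est}.

\emph{The polydisc.} The module $H^2(C^S)$ surjects onto the sum of the local modules $H^2$ at the $\lambda_j$, which tend to $R_{A'}/(y_j,e_\tau(g))$. So the limit of $\det C^S$ lies in the ideal $\prod_j(y_j,e_\tau(g))$. The Euler factors at $S$ are not zero-divisors modulo this ideal, whose generators do not involve $\Gamma$. Hence
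$$D_{A'}=\sum_{J\subset\{1,\dots,s\}}f_J\cdot e_\tau(g)^{|J|}\prod_{j\notin J}y_j,\qquad f_J\in R_{A'}.$$
Since $e_\tau(g)\equiv0\bmod\vpi^m$ at $u$, the estimate \eqref{est} gives $v_\vpi(f_\emptyset(u'))\leq c$.

Put $y_j=\vpi^Ny_j'$. Rescale local coordinates at the smooth point $u$ so that every element of $R_A$ is congruent to its value at $u$ modulo $\vpi^m$. On the resulting polydisc, $f_\emptyset$ is constant modulo $\vpi^N$, and the terms with $J\neq\emptyset$ are divisible by $\vpi^{sN+c+1}$. This proves part 2.

The polydiscs do not depend on $\tau$. Let $\alpha$ be the eigenvalue of $\rho_x(\tau)$ near $\alpha_0$. For $\tau$ close to $\tau_0$, both polydiscs contain points over $x$ with $y=0$ and $[g]=\alpha^{-1}$. The equation $e_\tau(g)=0$ involves only $\I$ and $[g]$, and it is smooth at $(x,\alpha^{-1})$. This proves part 3.
\end{proof}

A power series as in part 2 is squarefree, and each of its factors is congruent to a unit times a product of some of the $y_j'$. If $s=1$, its zero locus is a graph over the other coordinates. In that case a unique component of $\{D_{A'}=0\}$ meets the polydisc, and it contains $Z$.

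\section{Proof of the main theorems}\label{s5}

We first pass to the limit in the reciprocity law. We then prove the divisibility locally, and finally combine it with Wan's theorem.

\subsection{Torsion slices}
Let $A$ be a family as in Proposition \ref{link}. For a weight-two point $x$ and a finite-order character $\xi$ of $\Gamma^+\ts A^+$, we have specialisations
$$D_A^\nt(x,\xi),\ L^\nt_A(x,\xi)\in\OO\llb\Gamma^-_{E^\nt}\ts A^-\rrb.$$

\begin{prop}\label{slice}
Suppose that $D_A^\nt(x,\xi)\neq0$, and let $N$ be the order of $\xi$. There is a non-zero $h\in\OO\llb\Gamma^-_{E^\nt}\rrb$ such that
$$\{D_A^\nt(x,\xi)=0\}\subset\Big\{h\prod_{j\bmod N}L_A^\nt(x,\xi^j)=0\Big\}.$$
\end{prop}

\begin{proof}
Let $\mathscr T$ be the twist of $T_x$ by the tautological character of $\Gamma^-_{E^\nt}$. For the places $v\in S$ and $w\mid p$ of $E^\nt$, choose Frobenius lifts $\phi_v$, and inertia elements $g_w$ that are non-trivial in $\Gamma^-_{E^\nt}$. Put
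$$h=\prod_v\det(1-\phi_v^N\,|\,\mathscr T\oplus\mathscr T(-1))\prod_w\det(1-g_w^N\,|\,\mathscr T_w^-\oplus\mathscr T_w^+(-1)).$$
The factor at $v$ is non-zero. Indeed, if $\rho$ or $\chi$ ramifies at $v$, then $v$ is split and $\phi_v$ has infinite order in $\Gamma^-_{E^\nt}$. Otherwise we use the purity of $T_x$.

Fix $k$ with $p^k\geq N$. Through $t_k^+$, the character $\xi$ defines a character of $G_F$. Together with $F^\nt$, it cuts out a good field $F_1$, whose degree over $F^\nt$ divides $N$. This field does not depend on $n$. Denote limits over $n$ alone by a superscript $(k)$.

Apply Proposition \ref{ES} to $F_1$ and to the sets $Q_{k,n}$. We omit from these sets the places introduced for $A^+$; they are inactive and independent of $n$, so they contribute only units and constants. By part 1 of that proposition and the factorisation of $L$-functions, every zero of the limit $\Theta^{(k)}$ is a zero of $\prod_jL^{\nt,(k)}(x,\xi^j)$.

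Let $u$ be a zero of $D^{\nt,(k)}(x,\xi)$ with $h(u)\neq0$. Suppose first that, for each active place, either its variable $y$ or its Euler factor over $E_1$ is non-zero at $u$. Then the local terms in \eqref{PT} over $E_1$ are bounded, and the hypotheses of Proposition \ref{ES}(2) hold with a fixed $b$. The determinant over $E_1$ vanishes at $u$. So for each $m$ and almost all $n$, the group $\Sel_m^*(u)$ over $E_1$ has an element of order at least $\vpi^{m-c}$. Letting $m$ grow, we get $\Theta^{(k)}(u)=0$.

The Euler factors at active places are non-zero functions of the variables of $A_0^-$. So the points we excluded lie in codimension two, and the inclusion holds at stage $k$ by taking closures.

Finally let $k\to\infty$. Given a zero $u$ of $D_A^\nt(x,\xi)$, choose a line through $u$ on which this function is not identically zero. By continuity of roots, $u$ is a limit of zeros of the functions $D^{\nt,(k)}(x,\xi)$ on that line. As $h$ is independent of $k$, the inclusion follows.
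\end{proof}

\subsection{The divisibility}

\begin{prop}\label{main}
The element $D$ divides $L$ in the local ring of every regular point $u\in\X^\circ$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to simple zeros.} Let $x$ be the image of $u$ in $\X_{\G}$. By \eqref{null}, we can choose $\tau_0$ and $\alpha_0$ as in Proposition \ref{link}. Lift $u$ to $R_{A_0}$ so that
$$u(a)=u(b)=\alpha_0^{-1},\qquad u(a^\cc)\neq\alpha_0^{\pm1},\qquad u(b^\cc)=\alpha_0.$$
Apply Proposition \ref{link} at $u$ with $g=a$ and $\varepsilon=1$, first to $T\ot\eta'$ and then to $T$. Each time, choose $\tau$ so that the new Euler factors do not vanish at $u$. We obtain a family $A_1$, in which $u$ is still regular. We write $L_1$, $D_1$, and so on, for its functions.

All the $D_1(\sigma)$ and $L_1(\sigma)$ are non-zero, and $D_1$ is squarefree at $u$. It suffices to prove:
\begin{equation}\label{goal}
\text{$L_1$ vanishes on every component $W$ of $\{D_1=0\}$ through $u$.}
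\end{equation}
Indeed, $D_1$ then divides $L_1$ at $u$. Setting $y=0$, cancelling the Euler factors and using Lemma \ref{dummy} gives the proposition.

\emph{Step 2: a symmetric component containing $W$.} In the polydisc at $u$, let only the $y_j$ and $[b^\cc]$ vary. There $D_1$ is still squarefree, and has no component on which $[b^\cc]$ is constant. So $W$ contains a regular point $u_1$ near $u$ with
$$s(u_1)=1,\qquad u_1(b)=\alpha_0^{-1},\qquad u_1(b^\cc)\neq\alpha_0^{\pm1}.$$
Let $[b]$ vary in place of $[b^\cc]$, and apply $\iota$. By \eqref{FED}, we find a point $u_2\in\iota W$ over $x$ with the same three properties. Also by \eqref{FED}, $D_1$ vanishes on $\iota W$.

Apply Proposition \ref{link} to $u_1$ and $u_2$, with $g=b$ and $\varepsilon=\varepsilon_0$. Write $b=b^+b^-$ with $b^\pm\in A_0^\pm$, and let $\alpha(x')^{\pm1}$ be the eigenvalues of $\rho_{x'}(\tau)$. By \eqref{null}, we may impose the following countably many conditions on $\tau$.
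\begin{enumerate}
\item[(i)] The function $e_\tau(b)$ has no component in common with any $D_1(\sigma)$ or $L_1(\sigma)$, and $e_\tau(b)e_\tau(b^\cc)$ is non-zero at $u_1$.
\item[(ii)] For every weight-two point $x'$, the number $\alpha(x')$ is not a root of unity.
\item[(iii)] For every weight-two point $x'$, no non-zero $L_1^\nt(x',\xi)$ is divisible by $[b^-]-\zeta\alpha(x')^{\pm1}$ with $\zeta$ a root of unity.
\end{enumerate}
We obtain functions $L_2$, $D_2$ with one new variable $y$, and a component $Z$ of $\{y=0,\ e_\tau(b)=0\}$. By (i), both $D_2|_{y=0}$ and $L_2|_{y=0}$ have a simple zero along $Z$. Hence
\begin{equation}\label{uniq}
\text{each of $\{D_2=0\}$ and $\{L_2=0\}$ has a unique component containing $Z$.}
\end{equation}
Let $P$ be this component of $\{D_2=0\}$. By the remark after Proposition \ref{link}, it is the unique component through $u_1$, and also the unique one through $u_2$. So it contains both $W$ and $\iota W$. By \eqref{FED}, $\iota P$ is also a component, and it contains $u_1$. Therefore
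$$\iota P=P.$$

\emph{Step 3: the slices near $Z$.} Consider the points $z\in Z$ with the following properties. The point $z$ lies over a weight-two point $x'$ at which $\Omega'$ is a unit. Its restriction $\xi$ to $\Gamma^+\ts A_0^+$ has finite order, equal to the order of $\zeta:=\xi(b^+)$. All the $L^\nt(x',\xi^j)$ are non-zero, and no $D_1(\sigma)$ vanishes at $z$.

These points are dense in $Z$. Indeed, $Z$ is finite and surjective over the space obtained by omitting the coordinates $y$ and $[b^-]$. The characters $\xi$ in question are dense. For each of them, Lemma \ref{nat} shows that the condition on $L^\nt$ excludes only a proper closed set of $x'$.

Fix such a point, and work in the space of $\OO\llb\Gamma^-_{E^\nt}\ts A_2^-\rrb$, where $A_2$ is the family of Step 2. The new active places have residue degree two in $E^\nt$. So the restriction of $D_2^\nt(x',\xi^j)$ or $L_2^\nt(x',\xi^j)$ to $y=0$ is the corresponding function for $A_1$, times a power of
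$$E_j:=\det\big(1-\rho_{x'}(\tau)^2\zeta^{2j}[b^-]^2\big)\cdot\det\big(1-\rho_{x'}(\tau)^2\zeta^{2j}[b^-]^{-2}\big).$$
By (ii), $E_j$ and $E_1$ have a common zero only if $\xi^j=\xi^{\pm1}$.

By \eqref{artin}, $D_1^\nt(x',\xi)$ does not vanish at $z$. Let $P'$ be a component of $\{D_2^\nt(x',\xi)=0\}$ through $z$. Near $z$, it meets $\{y=0\}$ in a hypersurface contained in $\{E_1=0\}$. So it contains the whole of
$$Z':=\{y=0,\ [b^-]=z(b^-)\}.$$
The function $h$ of Proposition \ref{slice} does not vanish identically on $Z'$. Neither does $L_2^\nt(x',\xi^j)$ for $\xi^j\neq\xi^{\pm1}$. Indeed, $E_j$ is a non-zero constant on $Z'$, and $L_1^\nt(x',\xi^j)$ is non-zero by Lemma \ref{dummy} and Proposition \ref{link}(1), so that (iii) applies.

By Proposition \ref{slice}, one of $L_2^\nt(x',\xi^{\pm1})$ vanishes on $P'$. By \eqref{FE}, these two functions have the same zeros. This holds for every $P'$ through $z$. Restricting by \eqref{artin} to the slice $H_z$ of $R_{A_2}$ defined by $(x',\xi)$, we conclude that
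\begin{equation}\label{near}
\Pi:=\prod_{\sigma\in\widehat G}L_2(\sigma)\quad\text{vanishes on $P\cap H_z$ near $z$.}
\end{equation}

\emph{Step 4: from the slices to $P$.} Suppose that $\Pi$ does not vanish on $P$. As $Z$ has codimension one in $P$, we can write $P\cap\{\Pi=0\}=Z\cup Z_1$, with $Z_1$ closed and not containing $Z$. Choose $z\notin Z_1$ as in Step 3. The set $P\cap H_z$ has codimension at most one in $H_z$ at $z$, whereas $Z\cap H_z$ has codimension two. This contradicts \eqref{near}. So $L_2(\sigma)$ vanishes on $P$ for some $\sigma\in\widehat G$.

\emph{Step 5: removing the twist.} If $\sigma$ has even order, then $\sigma(\varepsilon_0)=-1$ and the new Euler factors of $T\ot\sigma$ are units. Then $L_2(\sigma)|_{y=0}$ is a unit times $L_1(\sigma)$, which does not vanish on $Z$ by (i). So $\sigma$ has $p$-power order, and acts as a translation that preserves $Z$.

Thus $L_2$ vanishes on $\sigma P$. By \eqref{FE}, it also vanishes on $\iota\sigma P=\sigma^{-1}\iota P=\sigma^{-1}P$. Both hypersurfaces contain $Z$, so they coincide by \eqref{uniq}. Hence $\sigma^2P=P$. As $\sigma$ has odd order, we get $\sigma P=P$.

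So $L_2$ vanishes on $P\supset W$. On $y=0$, it is a unit times $e_\tau(b)e_\tau(b^\cc)L_1$, and the first two factors do not vanish at $u_1\in W$. This proves \eqref{goal}.
\end{proof}

\subsubsection*{Completion of the proof of Theorem \ref{A}}
The inertia group at each $w\mid p$ has rank at least two in $\Gamma$. So the non-regular points of $\X^\circ$ lie in codimension at least two, and $L/D$ is regular on $\X^\circ$ by Proposition \ref{main}. Since $R$ is normal, $L/D$ is multiplied into $R$ by a non-zero element of $\I$. As $L=\Omega\cdot\Lp$, this proves part 1.

For part 2, apply Proposition \ref{MS} with $x_0=x$. The restriction of $L$ to the fibre over $x$ is then a non-zero multiple of $\mathscr L_x$, and we specialise the divisibility. \qed

\begin{proof}[Proof of the Corollary]
Choose a non-square $q\neq-1$ in $\mathbf F_p^\ts$. The only possible quadratic extension of $F$ in $F(\mathsf A[p])$ is cut out by the square class of the determinant. So ${\rm diag}(1,q)$ is the image of an element of $G_F-G_E$, and (adm) holds. By the Weil bounds, the factors at $p$ in \eqref{val} are finite and non-zero, and the Bloch--Kato conditions at $p$ are the ordinary ones. Theorem \ref{A}(2) gives $D_x(\nu)\neq0$, so the Selmer complex at $\nu$ is acyclic after inverting $p$.
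\end{proof}

\subsection{The equality}
We use the following case of \cite[Theorem 3]{Wan}; its hypotheses are also recalled in \cite[\S\S2--3]{BCS}.

Let $F'$ be totally real of even degree, with $p\geq7$ unramified. Let $\pi'$ be ordinary, of parallel weight two and trivial central character, with squarefree conductor $\fn'$ prime to $p$. Suppose that its residual representation satisfies (img) and ramifies at every prime dividing $\fn'$. (Then $\pi'$ is a minimal lift, and the conditions that Wan takes from Fujiwara hold.) Let $M/F'$ be a CM extension that ramifies at some finite place. Suppose that it splits at the places dividing $2p\fn'$ and at those ramified over $\Q$. Then, over the parallel-weight family through $\pi'$ and in the cyclotomic and anticyclotomic variables of $M$, the $p$-adic $L$-function divides the characteristic ideal of the dual Selmer group.

Up to divisors pulled back from the weight variable, that characteristic ideal is generated by our determinant over $M$, as the local terms in \eqref{PT} at $p$ are supported in codimension two. To the same extent, Wan's $p$-adic $L$-function is determined by its interpolation property, and so agrees with ours.

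\begin{proof}[Proof of Theorem \ref{B}]
Let $v_0\nmid2D_F\fn$ be ramified in $E$. Since $p$ is unramified, an inertia group above $p$ contains elements with residual eigenvalues $1$ and $\overline\chi_{\rm cyc}$, for every value of $\overline\chi_{\rm cyc}$. This gives (dist). Multiplying such an element by an inertia element at $v_0$ gives (adm).

Write $E=F(\sqrt\Delta)$, and let $\Sigma$ be the set of places other than $v_0$ that divide $2p\fn D_FD_{E/F}$. By the Chebotarev theorem for ray class groups, there is a totally positive $\delta\in F$ with the following properties. It lies in $\Delta F_v^{\ts2}$ for $v\in\Sigma$, and in a prescribed class of units modulo squares at $v_0$. Its divisor outside $\Sigma$ is a single prime $\mathfrak r$. The Hilbert symbol $(\cdot,\Delta)_{v_0}$ is non-trivial on units. By Hilbert reciprocity, we can therefore prescribe the class at $v_0$ so that $\mathfrak r$ splits in $E$.

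Let $F'=F(\sqrt\delta)$, with character $\eta'$, and let $M=EF'$. Then $M/F'$ splits above $\Sigma\cup\{\mathfrak r\}$ and ramifies above $v_0$, and $p$ is unramified in $F'$. So Wan's theorem applies to the base change of $\pi_0$. Restricting it to the characters of $\Gamma_0$, we find that
\begin{equation}\label{wan}
L\cdot L(\eta')\quad\text{divides}\quad D\cdot D(\eta')
\end{equation}
on $\X_{\Y}$, away from finitely many fibres. Here we normalise $L$ and $L(\eta')$ by applying Proposition \ref{MS} at a given weight-two point $x\in\Y$.

Neither $L$ nor $L(\eta')$ vanishes identically on $\X_{\Y}$, because $\X_{\Y}$ contains a dense set of critical points in the range of absolute convergence. Proposition \ref{main}, applied to $T$ and to $T\ot\eta'$, gives $L=qD$ and $L(\eta')=q'D(\eta')$, with $q$ and $q'$ regular over $\X^\circ_{\G}$. By \eqref{wan}, the product $qq'$ has no zeros on $\X_{\Y}$ outside finitely many fibres. So the same holds for $q$, which is the first assertion.

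If $\mathscr L_x$ is non-zero on $\Gamma_0$, the fibre over $x$ is not one of those on which $q$ vanishes. So $q$ is invertible on it, which is the second assertion.
\end{proof}

\end{document}
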